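\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title[Bounded gauges for connections with curvature in $L^n$]{A Chern--Simons approach to bounded gauges for connections with curvature in $L^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connection on $\R^n$ with compact structure group admits a global gauge in which $\|A\|_{L^\infty}\le C\|F_A\|_{L^n}$. This is the non-abelian form of a theorem of J.~Bourgain and H.~Brezis, and it holds at the exponent where the Coulomb gauges of K.~Uhlenbeck cease to be bounded. We determine all the exponents $p>n/2$ for which a scale invariant estimate by $\|F_A\|_{L^p}$ holds. For every principal bundle over a closed manifold, we also find the optimal power of $\|F_A\|_{L^p}$ which controls the uniform distance from a gauge orbit to a reference connection. The proof reduces the question to linear estimates on Chern--Simons forms by quantitative obstruction theory.
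\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{Setting of the problem and main results}
Let $n\ge2$ and let $G\subset U(N)$ be a nontrivial compact connected Lie group with Lie algebra $\g$. Matrices are measured in the Hilbert--Schmidt norm. A connection on $\R^n$ is a $\g$-valued $1$-form $A$. Its curvature, and its transform by a gauge transformation $g:\R^n\to G$, are
$$F_A:=dA+A\wedge A\qquad\mbox{and}\qquad A^g:=g^{-1}Ag+g^{-1}dg\,.$$
We use the same notation on a principal $G$-bundle. Connections and gauge transformations are smooth unless otherwise stated.

The function $|F_A|$ does not depend on the gauge, and a basic problem is to find a gauge in which it controls $A$. The fundamental result is due to K.~Uhlenbeck (\cite[Theorem 1.3]{U}, see also \cite[Chapter 6]{We}). Here $\B_r$ is the ball of radius $r$ centered at the origin.

\begin{thm}\label{uhl}
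Let $n/2<p<\infty$. There are $\varepsilon,C>0$ such that, for every connection $A$ on $\overline{\B}_2$ with $\|F_A\|_{L^p(\B_2)}\le\varepsilon$, some $g\in W^{2,p}(\B_2;G)$ satisfies
$$d^*A^g=0\qquad\mbox{and}\qquad\|A^g\|_{W^{1,p}(\B_2)}\le C\|F_A\|_{L^p(\B_2)}\,.$$
\end{thm}

For $p>n$ these Coulomb gauges are bounded. The compactness theorem of \cite{U} then shows that, on a bundle over a closed manifold with a reference connection $A_0$,
\begin{equation}\label{soft}
\inf_g\|A^g-A_0\|_{L^\infty}\le\Psi\big(\|F_A\|_{L^p}\big)
\end{equation}
for some unspecified function $\Psi$. For $p=n$ the argument fails, since functions in $W^{1,n}$ may concentrate logarithmically. For instance, if $G=U(1)$ and $v=x_1\log\log(1/|x|)$ near the origin, then $A=i(\partial_2v\,dx_1-\partial_1v\,dx_2)$ is in Coulomb gauge, has curvature in $L^n$, and is unbounded.

In the abelian case, J.~Bourgain and H.~Brezis \cite{BB} discovered that another gauge is bounded. Their result reads as follows (see \cite[Theorem 5]{BB} for the first part, \cite[Lemma 4.4]{BV} for the second, and the survey \cite{VS}).

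\begin{thm}\label{bb}
Let $1\le j\le n-1$.
\begin{enumerate}
\item Every closed $(j+1)$-form $f\in L^n(\R^n)$ can be written $f=d\beta$, with $\beta$ continuous and $\|\beta\|_{L^\infty}\le C\|f\|_{L^n}$.
\item Every $j$-form $v\in W^{1,n}(\B_2)$ can be written $v=\beta+dw$, with $\beta$ continuous and
$$\|\beta\|_{L^\infty}+\|\beta\|_{W^{1,n}}+\|w\|_{W^{2,n}}\le C\|v\|_{W^{1,n}}\,.$$
\end{enumerate}
\end{thm}

Two questions arise, to which we know of no earlier answer for non-abelian groups. Does the $L^n$ norm of the curvature control a connection uniformly, in a suitable gauge? And what is the true growth of $\Psi$ in \eqref{soft}?

\medbreak
On a ball and for small curvature, the first question can be treated by perturbation from Theorem \ref{bb}. The difficulty lies at large scales. The space $L^n$ is subcritical for the nonlinearity, so that a connection on $\R^n$ with small $\|F_A\|_{L^n}$ may contain arbitrarily many instantons. Gluing local gauges then creates topological charges, which must be carried to infinity without accumulating anywhere.

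\medbreak
Our strategy is to show that these charges are measured, up to bounded errors, by the Chern--Simons forms, and to apply Theorem \ref{bb} to those forms. To pass from forms to maps we round a real cochain to an integral one. This device comes from the quantitative homotopy theory initiated by M.~Gromov \cite{Gro}, in the form given to it in \cite{CDMW,Ma}.

\medbreak
Global gauges for large curvature have mainly been studied in the critical space $L^{n/2}$. In dimension four, M.~Petrache and T.~Rivi\`ere \cite{PR} obtained gauges controlled in $L^{4,\infty}$, by an argument which also glues Uhlenbeck gauges along a triangulation, and Y.~Wang \cite{Wa} obtained Coulomb gauges of this kind. These gauges may have singular points. S.-J.~Oh and D.~Tataru \cite{OT} constructed good gauges on $\R^n$, with bounds involving the concentration scales of the curvature. In another direction, S.~Chanillo and J.~Van Schaftingen \cite{CV} bounded the holonomy along a loop $\Gamma$ by the curvature on a spanning disc, and hence by $|\Gamma|^2\|F_A\|_{L^\infty}/4\pi$.

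\bigbreak
To state our results, set
$$\theta(p):=\frac{1}{2-n/p}\qquad\mbox{and}\qquad
p_*:=\left\{\begin{array}{ll}
n&\mbox{if $\g$ has a nontrivial center},\\
2n&\mbox{if $\g$ is semisimple and $n\ge4$},\\
\infty&\mbox{if $\g$ is semisimple and $n\le3$}.
\end{array}\right.$$
The function $\theta$ is decreasing, with $\theta(n)=1$, $\theta(2n)=2/3$ and $\theta(\infty)=1/2$.

\begin{thm}\label{main1}
Let $n\le p\le p_*$. There is $C=C(n,p,G)$ such that every connection $A$ on $\R^n$ with $F_A\in L^p$ admits a gauge transformation $g$ with
\begin{equation}\label{est1}
\|A^g\|_{L^\infty(\R^n)}\le C\,\|F_A\|_{L^p(\R^n)}^{\theta(p)}\,.
\end{equation}
In particular, for every $G$, some gauge satisfies $\|A^g\|_{L^\infty}\le C\|F_A\|_{L^n}$.
\end{thm}

\begin{thm}\label{main2}
Let $P$ be a principal $G$-bundle over a closed Riemannian manifold $M$ of dimension $n$, let $A_0$ be a connection on $P$, and let $n\le p\le\infty$. There is $C$ such that every connection $A$ on $P$ admits a gauge transformation $g$ with
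\begin{equation}\label{est2}
\|A^g-A_0\|_{L^\infty(M)}\le C\,\big(1+\|F_A\|_{L^p(M)}\big)^{\theta(\min(p,p_*))}\,.
\end{equation}
\end{thm}

The next proposition, proved in Appendix \ref{appsharp}, shows that both statements are optimal.

\begin{prop}\label{sharp}\quad
\begin{enumerate}
\item If $n/2<p\le\infty$ and $p\notin[n,p_*]$, then \eqref{est1} fails, even for compactly supported connections.
\item For every $M$, $P$ and $A_0$, the exponent in \eqref{est2} cannot be lowered. If $1\le p<n$, then $\inf_g\|A^g-A_0\|_{L^\infty}$ is unbounded on a family of connections whose curvatures are bounded in $L^p$.
\end{enumerate}
\end{prop}

\begin{rems}\quad
\begin{itemize}
\item The exponent in \eqref{est1} is forced by scaling.
\item Let $\Gamma$ be a $C^1$ loop in $\R^n$. Parallel transport along $\Gamma$ defines an element ${\rm hol}_\Gamma(A)$ of the universal cover of $G$, whose conjugacy class is gauge invariant. In the gauge $g$ this transport has speed at most $\|A^g\|_{L^\infty}$. Theorem \ref{main1} thus gives
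$${\rm dist}\big({\rm hol}_\Gamma(A),1\big)\le C\,|\Gamma|\,\|F_A\|_{L^n(\R^n)}\,.$$
The left-hand side is the amplitude studied in \cite{CV}. For $G=U(1)$ this is the circulation inequality of J.~Bourgain, H.~Brezis and P.~Mironescu \cite{BBM}.
\item Our constants involve the homotopy groups of $G$ and are not explicit.
\end{itemize}
\end{rems}

\subsection{Layout of the paper}
Section \ref{back} gathers the analytic and topological tools. Theorems \ref{main1} and \ref{main2} are proved together in Section \ref{proof}. Section \ref{app} contains a cohomological property of the gauge group, needed only for closed manifolds, and the proof of Proposition \ref{sharp}.

From now on $M$ is either a closed manifold or $\R^n$. In the second case $P$ is trivial and $A_0=0$. We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $G$, $p$, $M$, $P$ and $A_0$, but never on $A$.

\section{Background material}\label{back}

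We begin with a global form of Theorem \ref{bb}.

\begin{lem}\label{lin}
Let $1\le j\le n$ and let $\alpha$ be a smooth $j$-form on $M$ with $d\alpha\in L^n$. Let $h$ be the harmonic part of $\alpha$ if $M$ is closed, and $h=0$ if $M=\R^n$. Then
$$\alpha=h+\beta+d\gamma\,,$$
where $\beta$ and $\gamma$ are continuous and $\|\beta\|_{L^\infty}\lesssim\|d\alpha\|_{L^n}$.
\end{lem}

\begin{proof}
If $j=n$, then $\alpha-h$ is exact and we take $\beta=0$. Let $j<n$. On $\R^n$, take $\beta$ from the first part of Theorem \ref{bb} with $f=d\alpha$. The Poincar\'e homotopy formula gives a continuous primitive of the continuous closed form $\alpha-\beta$.

On a closed manifold, the Hodge decomposition reads $\alpha=h+v+d\phi$, with $\phi$ smooth and $\|v\|_{W^{1,n}}\lesssim\|d\alpha\|_{L^n}$. Fix a finite partition of unity $(\chi_k)$ in coordinate balls. Fix also cut-off functions $\tilde\chi_k$, supported in the same balls and equal to one on ${\rm supp}\,\chi_k$. The second part of Theorem \ref{bb} gives $\chi_kv=\beta_k+dw_k$, whence
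$$\chi_kv=\big(\tilde\chi_k\beta_k-d\tilde\chi_k\wedge w_k\big)+d(\tilde\chi_kw_k)\,.$$
We sum over $k$ and use the embedding $W^{2,n}\hookrightarrow C^0$.
\end{proof}

As $\gamma$ and $d\gamma$ are continuous, mollification shows that Stokes' formula holds for $\gamma$ on smooth simplices.

\medbreak
Gauge transformations are the sections of the bundle $\pi:\cG\to M$ with fiber $G$ which is associated with $P$ by conjugation. It will be enough to construct Lipschitz ones.

\begin{lem}\label{smooth}
Let $A$ and $A'$ be connections on a principal $G$-bundle over a Riemannian manifold, and let $R>0$. If a locally Lipschitz gauge transformation $g$ satisfies $|A^g-A'|\le R$ almost everywhere, then a smooth one satisfies the same bound with $2R$.
\end{lem}

\begin{proof}
View $g$ as a section of the associated bundle of $N\times N$ matrices, endowed with the covariant derivative $Dg:=dg+Ag-gA'$. Then $|Dg|=|A^g-A'|$. Take a locally finite partition of unity $(\chi_k)$ with compact supports in trivializing charts, and let $g_k$ be a mollification of $g$ in the $k$-th chart. As the mollification parameter tends to zero, $g_k\to g$ uniformly and $\limsup\|Dg_k\|_{L^\infty}\le R$ on ${\rm supp}\,\chi_k$. For $\tilde g:=\sum\chi_kg_k$ we have
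$$D\tilde g=\sum\chi_kDg_k+\sum d\chi_k\otimes(g_k-g)\,.$$
We can therefore arrange that $|D\tilde g|\le3R/2$ and that $|\tilde g-g|$ is uniformly as small as we wish.

The nearest point projection $\Pi$ onto $G$ commutes with left and right multiplication by $G$. Hence $\Pi\tilde g$ is a gauge transformation and $D(\Pi\tilde g)=d\Pi_{\tilde g}(D\tilde g)$. It remains to note that $\|d\Pi\|\le4/3$ near $G$.
\end{proof}

We next recall the Chern--Simons forms (see \cite{CS,GHV}). The invariant polynomials on $\g$ form a polynomial algebra, of which we fix homogeneous generators. For $j=2m-1$, we collect the generators of degree $m$ into a map $f_j:\g\to V_j$, where $V_j$ is a Euclidean space, possibly zero. For even $j$ we put $V_j=0$. If $\g$ is semisimple, then $V_1=0$. Identifying $f_j$ with its polarization, we associate with two connections the $V_j$-valued $j$-form
$$\cs_j(A',A):=m\int_0^1f_j\big(A'-A,F_{A_t},\dots,F_{A_t}\big)\,dt\,,\qquad A_t:=(1-t)A+tA'.$$
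It is antisymmetric in $(A',A)$ and natural under pull-back. It is unchanged when both connections undergo the same gauge transformation. Moreover,
\begin{align}
d\,\cs_j(A',A)&=f_j(F_{A'})-f_j(F_A)\,,\label{dcs}\\
\cs_j(A'',A)&=\cs_j(A'',A')+\cs_j(A',A)+dQ\,.\label{triangle}
\end{align}
Here $Q=0$ if $m=1$. Otherwise $Q$ is a constant multiple of the average of $f_j(A'-A,A''-A,F,\dots,F)$, where $F$ runs over the curvatures of the convex combinations of $A$, $A'$ and $A''$. The curvature of a convex combination $\sum t_kA_k$ is
$$\sum_kt_kF_{A_k}-\sum_{k<l}t_kt_l\,(A_k-A_l)\wedge(A_k-A_l)\,.$$
Consequently \emph{$\cs_j$ and $Q$ are bounded pointwise in terms of the differences and the curvatures of the connections involved.}

Let $u^{-1}du$ be the Maurer--Cartan form of $G$. Then $\eta_j:=\cs_j(u^{-1}du,0)$ is a closed bi-invariant form on $G$. By the transgression theorem \cite{GHV}, the components of the $\eta_j$ freely generate the exterior algebra $H^*(G;\R)$. Together with the Cartan--Serre theorem \cite{FHT}, this gives the following classical statement.

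\begin{thm}\label{serre}
For $j\ge1$, the group $\pi_j(G)$ is abelian and finitely generated, and the homomorphism
$$I_j:\pi_j(G)\to V_j\,,\qquad I_j[u]:=\int_{{\mathbb S}^j}u^*\eta_j\,,$$
induces an isomorphism $\pi_j(G)\otimes\R\simeq V_j$. In other words, its kernel is finite and its image is a lattice of full rank.
\end{thm}

Since $G$ is a connected group, base points play no role in $\pi_j(G)$, and the homotopy groups of the fibers of $\cG$ are canonically identified with those of $G$. We use elementary obstruction theory as in \cite{St}. We also use that smooth forms can be integrated on Lipschitz chains, compatibly with Stokes' formula and with the de Rham isomorphism.

Finally, the bundle $\pi^*P$ over $\cG$ carries a tautological gauge transformation ${\bf t}$. Given a connection $B$ on $P$, we define two smooth forms on $\cG$:
\begin{equation}\label{Omega}
\Omega_j:=\cs_j\big((\pi^*B)^{\bf t},\pi^*A_0\big)\,,\qquad\Xi_j:=\Omega_j-\pi^*\cs_j(B,A_0)\,.
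\end{equation}
For any section $g$ we have $g^*\Omega_j=\cs_j(B^g,A_0)$. By \eqref{dcs}, the form $\Xi_j$ is closed. It restricts to $\eta_j$ on each fiber, and its pull-back by the unit section vanishes.

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{proof}

\subsection{Scheme of the proof}
There are three steps. In the first, we build bounded gauges on balls of radius $1/\lambda$, where $\lambda$ is comparable to the bound we aim at. Averaging the corresponding flat connections, we replace $A$ by a connection $B$, at distance $O(\lambda)$ from $A$, whose curvature is $O(\lambda^2)$ everywhere.

The second step is the heart of the argument. We show that a connection with bounded curvature has a bounded gauge as soon as its Chern--Simons forms are bounded modulo exact forms. The gauge is built by induction on the skeleta of a triangulation.

In the third step, we check this condition for $B$ at the scale $1/\lambda$, by means of Lemma \ref{lin}. The restriction $p\le p_*$ is what puts the characteristic forms of $B$ in $L^n$.

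\subsection{Reduction to bounded curvature}

\begin{lem}\label{local}
There are $\varepsilon_0,C>0$ such that, for every connection $A$ on $\overline{\B}_2$ with $\|F_A\|_{L^n(\B_2)}\le\varepsilon_0$, some smooth $g:\B_2\to G$ satisfies
$$\|A^g\|_{L^\infty(\B_2)}\le C\|F_A\|_{L^n(\B_2)}\,.$$
\end{lem}

\begin{proof}
The flat case is clear, so let $F_A\not\equiv0$. Denote by $X$ the Banach space of $\g$-valued $1$-forms in $W^{1,n}\cap L^\infty(\B_2)$, and consider
$$\Phi:X\times W^{2,n}(\B_2;\g)\to W^{1,n}(\B_2;\Lambda^1\otimes\g)\,,\qquad\Phi(a,\xi):={\rm e}^{-\xi}a\,{\rm e}^{\xi}+{\rm e}^{-\xi}d\,{\rm e}^{\xi}\,.$$
The embeddings $W^{2,n}\hookrightarrow L^\infty$ and $W^{1,n}\hookrightarrow L^{2n}$ show that $W^{2,n}$ is a Banach algebra acting boundedly on $W^{1,n}$ by multiplication. Thus $\Phi$ is smooth. Its differential at the origin is $(a,\xi)\mapsto a+d\xi$, which is onto by Theorem \ref{bb}. By the open mapping theorem of Graves \cite{Gra}, every small $b\in W^{1,n}$ is of the form $\Phi(a,\xi)$ with $\|a\|_X+\|\xi\|_{W^{2,n}}\lesssim\|b\|_{W^{1,n}}$.

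We apply this to $b=A^{g_1}$, where $g_1$ is given by Theorem \ref{uhl} with $p=n$. Then $g:=g_1{\rm e}^{-\xi}$ satisfies $A^g=a$, and $\|a\|_{L^\infty}\lesssim\|F_A\|_{L^n}$. Since $dg=ga-Ag$ is bounded, $g$ is Lipschitz, and Lemma \ref{smooth} ends the proof.
\end{proof}

Now let $n\le p\le\infty$ and let $A$ be a connection with $E:=\|F_A\|_{L^p(M)}<\infty$. On $\R^n$ we may assume that $E>0$, since a flat connection is gauge equivalent to zero. For a constant $K\ge1$, set
\begin{equation}\label{lambda}
\lambda:=KE^{\theta(p)}\quad\mbox{if }M=\R^n,\qquad\lambda:=K(1+E)^{\theta(p)}\quad\mbox{if $M$ is closed}.
\end{equation}

\begin{lem}\label{regul}
If $K$ is fixed large enough, independently of $A$, there is a connection $B$ such that
\begin{equation}\label{B}
\|A-B\|_{L^\infty}\lesssim\lambda\qquad\mbox{and}\qquad\|F_B\|_{L^q}\lesssim\lambda^{2-n/q}\quad\mbox{for all }p\le q\le\infty\,.
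\end{equation}
\end{lem}

\begin{proof}
Choose a maximal $(2\lambda)^{-1}$-separated family of points of $M$. Let $U_\nu$ and $U'_\nu$ be the balls of radii $1/\lambda$ and $2/\lambda$ around these points. For $K$ large, the balls $U'_\nu$ have bounded overlap and their normal coordinates are $2$-bi-Lipschitz. There is a partition of unity $(\chi_\nu)$ subordinate to $(U_\nu)$ with $|d\chi_\nu|\lesssim\lambda$. Put
$$e_\nu:=\lambda^{n/p-2}\|F_A\|_{L^p(U'_\nu)}\,.$$
By \eqref{lambda}, we have $e_\nu\le1/K$ and $\|(e_\nu)\|_{\ell^p}\lesssim1$.

Rescale $U'_\nu$ to $\B_2$. By H\"older's inequality, the curvature of the rescaled connection has $L^n$ norm $\lesssim e_\nu$. For $K$ large, Lemma \ref{local} provides a trivialization over $U'_\nu$. Its product connection $D_\nu$ is flat, and
$$|A-D_\nu|\lesssim\lambda e_\nu\quad\mbox{on }U_\nu\,.$$
Define $B:=\sum_\nu\chi_\nu D_\nu$. The first bound in \eqref{B} is immediate.

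Near a point of $U_\mu$, write $B=D_\mu+c$ with $c=\sum\chi_\nu c_\nu$ and $c_\nu=D_\nu-D_\mu$. Then $|c_\nu|\lesssim\lambda(e_\nu+e_\mu)$. Since $D_\nu$ and $D_\mu$ are flat, $d_{D_\mu}c_\nu=-c_\nu\wedge c_\nu$. Therefore
$$F_B=\sum_\nu d\chi_\nu\wedge c_\nu-\sum_\nu\chi_\nu\,c_\nu\wedge c_\nu+c\wedge c\,.$$
No derivative of the $c_\nu$ appears here, and we obtain $|F_B|\lesssim\lambda^2\sum_\nu e_\nu{\bf 1}_{U_\nu}$. Hence $\|F_B\|_{L^q}\lesssim\lambda^{2-n/q}\|(e_\nu)\|_{\ell^q}$, and we conclude by the inclusion $\ell^p\subset\ell^q$.
\end{proof}

\subsection{Construction of the gauge on the skeleta}
Let $\Delta^j$ be the standard $j$-simplex. We first solve the extension problem on a single simplex.

\begin{lem}\label{ext}
For $j\ge1$ and $R>0$, there is $R'$ with the following property. Let $u:\Delta^j\to G$ be a Lipschitz map such that
$${\rm Lip}\big(u|_{\partial\Delta^j}\big)\le R\qquad\mbox{and}\qquad\Big|\int_{\Delta^j}u^*\eta_j\Big|\le R\,.$$
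Then $u$ is homotopic, relative to $\partial\Delta^j$, to an $R'$-Lipschitz map.
\end{lem}

\begin{proof}
Otherwise there is a sequence $(u_k)$ of such maps for which the least Lipschitz constant in the relative homotopy class tends to infinity. By Ascoli's theorem, after extraction, the boundary values of all the $u_k$ are as close as we wish to those of the first term $u_1$.

Define $v_k$ to be a rescaled copy of $u_1$ on a fixed smaller concentric simplex. On the remaining collar, interpolate linearly between the boundary values of $u_1$ and of $u_k$, and project onto $G$. The maps $v_k$ are uniformly Lipschitz, and $v_k=u_k$ on $\partial\Delta^j$.

Let $d_k\in\pi_j(G)$ be the difference class of $u_k$ and $v_k$. The vectors
$$I_j(d_k)=\int_{\Delta^j}u_k^*\eta_j-\int_{\Delta^j}v_k^*\eta_j$$
are bounded, so by Theorem \ref{serre} the $d_k$ take finitely many values. For each of these values, fix a Lipschitz map with the boundary values of $u_1$ which differs from $u_1$ by that class. Substituting it for $u_1$ in the definition of $v_k$, we obtain uniformly Lipschitz maps homotopic to the $u_k$ relative to the boundary. This is a contradiction.
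\end{proof}

We call a locally finite smooth triangulation \emph{$\Lambda$-regular} if each simplex has a smooth parametrization $\varphi$ by a standard simplex such that $\Lambda^{-1}|v|\le|d\varphi(v)|\le\Lambda|v|$. In the next statement, the Riemannian metric on $M$ is arbitrary.

\begin{prop}\label{key}
Suppose that $M$ has a $\Lambda$-regular triangulation and that $|F_B|+|F_{A_0}|\le\Lambda$. Suppose also that, for $1\le j\le n$,
\begin{equation}\label{hyp}
\cs_j(B,A_0)=\beta_j+d\gamma_j\,,\quad\mbox{with $\beta_j$, $\gamma_j$ continuous and }|\beta_j|\le\Lambda\,.
\end{equation}
Then some gauge transformation $g$ satisfies $\|B^g-A_0\|_{L^\infty}\le C(n,G,\Lambda)$.
\end{prop}

\begin{proof}
In this proof, all bounds depend only on $n$, $G$ and $\Lambda$.

Let us first describe the problem over one simplex $\sigma$, of dimension $j\ge1$, which we identify with $\Delta^j$. In a radial gauge on $\Delta^j$, a connection form is bounded by a constant times the supremum of its curvature. We may thus trivialize $P$ over $\sigma$ and choose $k:\sigma\to G$ in such a way that
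$$A_0=a\,,\qquad B=b^k\,,\qquad|a|+|b|\le C\,.$$
We represent a section $g$ of $\cG$ over $\sigma$ by the map $u:=kg$. Then
\begin{equation}\label{repr}
B^g-A_0=u^{-1}du+u^{-1}bu-a\,.
\end{equation}
So, on $\sigma$ or on any of its faces, a bound on $B^g-A_0$ is equivalent to a bound on $du$. Here and below, forms on a simplex are restricted to its tangent directions.

In the coordinates $(x,u)\in\sigma\times G$, we have $\Omega_j=\cs_j(b^u,a)$. We apply \eqref{triangle} twice, with the intermediate connections $u^{-1}du$ and $0$. Since $\cs_j(b^u,u^{-1}du)=\cs_j(b,0)$, this gives
$$\Omega_j=\cs_j(b,0)+\eta_j+\cs_j(0,a)+dQ_\sigma\,.$$
The forms $\cs_j(b,0)$, $\cs_j(0,a)$ and $Q_\sigma$ are bounded by $C$ on $\sigma\times G$. Integrating over the graph of a Lipschitz map $u$, we get
\begin{equation}\label{compare}
\Big|\int_\sigma g^*\Omega_j-\int_\sigma u^*\eta_j\Big|\le C\big(1+{\rm Lip}(u|_{\partial\sigma})\big)^{j-1}.
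\end{equation}

\smallskip
Let $M_j$ be the $j$-skeleton. We prove the following claim by induction on $j$.
\begin{quote}
$(H_j)$ There is a continuous section $g$ of $\cG$ over $M$, homotopic to the unit section, which on every simplex of dimension at most $j$ is Lipschitz and satisfies $|B^g-A_0|\le C_j$ almost everywhere.
\end{quote}
The unit section satisfies $(H_0)$. Let $1\le j\le n$ and let $g$ satisfy $(H_{j-1})$. We shall deform $g$ several times over $M_j$. Each of these homotopies extends to $M$ by the homotopy extension property. After a first deformation, relative to $M_{j-1}$, we may assume that $g$ is Lipschitz on each $j$-simplex, with no control on the constants.

Consider the $V_j$-valued $j$-cochain
$$c(g)(\sigma):=\int_\sigma g^*\Omega_j=\int_\sigma g^*\Xi_j+\int_\sigma\beta_j+\int_{\partial\sigma}\gamma_j\,.$$
The first term on the right represents the class $g^*[\Xi_j]\in H^j(M_j;V_j)$. This class vanishes, because $g$ is homotopic to the unit section. The first and third terms are thus coboundaries. Hence there is a $V_j$-valued $(j-1)$-cochain $y$, on which we have no bound, such that
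\begin{equation}\label{cob}
|c(g)(\sigma)-\delta y(\sigma)|\le C\quad\mbox{for every $j$-simplex }\sigma.
\end{equation}
By Theorem \ref{serre}, for each oriented $(j-1)$-simplex $\tau$ we can choose $z(\tau)\in\pi_j(G)$ with
\begin{equation}\label{round}
|y(\tau)+I_j(z(\tau))|\le C\,.
\end{equation}

We now realize the cochain $z$ by a homotopy $H$ of $g$. Over $[0,1]\times\tau$, let $H$ be a Lipschitz section which coincides with the stationary homotopy $(t,x)\mapsto g(x)$ on the boundary, and differs from it by the class $z(\tau)$. The integral of $\Xi_j$ over the stationary homotopy is zero. As $\Xi_j$ is closed and restricts to $\eta_j$ on the fibers, we have
$$\int_{[0,1]\times\tau}H^*\Xi_j=I_j(z(\tau))\,.$$
For a $j$-simplex $\sigma$, set $H=g$ on $\{0\}\times\sigma$. Working in a trivialization, extend $H$ to $[0,1]\times\sigma$ by a Lipschitz retraction onto $(\{0\}\times\sigma)\cup([0,1]\times\partial\sigma)$. The section $g':=H(1,\cdot)$ agrees with $g$ on $M_{j-1}$. Stokes' formula for $\Xi_j$ on $[0,1]\times\sigma$ gives
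$$c(g')=c(g)+\delta(I_jz)\,.$$
By \eqref{cob} and \eqref{round}, it follows that $|c(g')(\sigma)|\le C$ for every $\sigma$.

Let $u$ represent $g'$ on $\sigma$. By $(H_{j-1})$ and \eqref{repr}, we have ${\rm Lip}(u|_{\partial\sigma})\le C$; for $j=1$ this holds simply because $G$ is compact. Then \eqref{compare} yields $|\int_\sigma u^*\eta_j|\le C$. Lemma \ref{ext} deforms $u$, relative to $\partial\sigma$, to a $C$-Lipschitz map. Doing so on every $j$-simplex and using \eqref{repr}, we obtain $(H_j)$.

The section given by $(H_n)$ is locally Lipschitz on $M$ and satisfies $|B^g-A_0|\le C_n$ almost everywhere. Lemma \ref{smooth} completes the proof.
\end{proof}

\subsection{Estimate of the Chern--Simons forms and conclusion}
On a closed manifold, the case $p>p_*$ follows from the case $p=p_*$ by H\"older's inequality. We therefore assume that $n\le p\le p_*$, and we take $\lambda$ and $B$ from Lemma \ref{regul}.

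Set $\alpha_j:=\cs_j(B,A_0)$ for $1\le j\le n$. We claim that
\begin{equation}\label{dalpha}
\|d\alpha_j\|_{L^n}\lesssim\lambda^j\,.
\end{equation}
There is nothing to prove unless $j=2m-1$, $V_j\ne0$ and $2m\le n$. In that case $mn\ge p_*$. Indeed, this is obvious if $p_*=n$, and if $\g$ is semisimple then $m\ge2$, so that $n\ge4$ and $p_*=2n$. We may thus apply \eqref{B} with $q=mn$, which gives
$$\|f_j(F_B)\|_{L^n}\lesssim\|F_B\|_{L^{mn}}^m\lesssim\lambda^{2m-1}\,.$$
The form $f_j(F_{A_0})$ vanishes on $\R^n$. On a closed manifold it is fixed and $\lambda\ge1$. Hence \eqref{dalpha} follows from \eqref{dcs}.

When $M$ is closed, we must also control the harmonic parts $h_j$ of the $\alpha_j$. Let $\kappa$ be the homomorphism of Proposition \ref{span} in the Appendix. Replacing $(A,B)$ by $(A^{g_0},B^{g_0})$ preserves \eqref{B} and \eqref{dalpha}, and adds $\kappa(g_0)$ to $(h_j)_j$. The image of $\kappa$ is a subgroup, independent of $A$, which spans the finite dimensional space $\bigoplus_jH^j(M;V_j)$. Every point of this space is therefore within a fixed distance of the image. Choosing $g_0$ accordingly, we may assume that $\|h_j\|_{L^\infty}\lesssim1\le\lambda^j$.

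In both cases, Lemma \ref{lin} now gives
$$\alpha_j=\beta_j+d\gamma_j\,,\quad\mbox{with $\beta_j$, $\gamma_j$ continuous and }\|\beta_j\|_{L^\infty}\lesssim\lambda^j\,.$$
Multiply the metric of $M$ by $\lambda^2$. This divides the pointwise norm of a $j$-form by $\lambda^j$, so that $F_B$, $F_{A_0}$ and the $\beta_j$ become bounded independently of $A$.

The new metric admits a $\Lambda$-regular triangulation with $\Lambda$ independent of $\lambda$. On $\R^n$, take a periodic one. On a closed manifold, fix a smooth triangulation and take its edgewise subdivision of order $\lceil\lambda\rceil$ (see \cite{EG}). In the affine coordinates of the original simplices, the new simplices are copies of finitely many models, scaled by $1/\lceil\lambda\rceil$.

Proposition \ref{key} thus applies. Returning to the original metric, we obtain a gauge transformation $g$ with $\|B^g-A_0\|_{L^\infty}\lesssim\lambda$. Since $|A^g-B^g|=|A-B|\lesssim\lambda$, we conclude that
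$$\|A^g-A_0\|_{L^\infty}\lesssim\lambda\,.$$
In view of \eqref{lambda}, this proves Theorems \ref{main1} and \ref{main2}.\qed

\section{Appendix}\label{app}

\subsection{Cohomology classes of gauge transformations}
The following fact is well known in the rational homotopy theory of gauge groups. We give a direct proof.

\begin{prop}\label{span}
Let $M$ be closed and set $\cH:=\bigoplus_{j=1}^nH^j(M;V_j)$. The classes
$$\kappa_j(g):=\big[\cs_j(B^g,A_0)-\cs_j(B,A_0)\big]=g^*[\Xi_j]$$
do not depend on $B$. The map $\kappa=(\kappa_j)_j$ is a homomorphism from the gauge group to $\cH$, and its image spans $\cH$.
\end{prop}

\begin{proof}
By \eqref{triangle} and gauge invariance, we have modulo exact forms
$$\cs_j(B^g,A_0)\equiv\cs_j(B^g,A_0^g)+\cs_j(A_0^g,A_0)=\cs_j(B,A_0)+\cs_j(A_0^g,A_0)\,.$$
Thus $\kappa_j(g)=[\cs_j(A_0^g,A_0)]$. Taking $B=A_0^{g'}$, we get $\kappa(g'g)=\kappa(g')+\kappa(g)$.

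Fix a triangulation, an integer $1\le j\le n$ and a $j$-cocycle $z$ with values in $\pi_j(G)$. Define a section $g$ over $M_j$ which equals $1$ on $M_{j-1}$ and represents $z(\sigma)$ on each $j$-simplex $\sigma$. Since $\delta z=0$, it extends to $M_{j+1}$.

Suppose that $g$ is defined on $M_l$, with $j+1\le l<n$. We may take it Lipschitz on each simplex. Its obstruction cocycle $o$, which has values in $\pi_l(G)$, satisfies
$$I_l(o(\sigma))=\int_{\partial\sigma}g^*\Xi_l\quad\mbox{for every $(l+1)$-simplex }\sigma.$$
So $I_lo$ is a coboundary. By Theorem \ref{serre}, the class of $o$ in $H^{l+1}(M;\pi_l(G))$ has finite order, say $r$. The pointwise power $g^r$ has obstruction cocycle $r\,o$. It therefore extends to $M_{l+1}$ after a modification in the interior of the $l$-simplices, and this modification does not affect $M_j$.

After finitely many steps and a smoothing homotopy, we obtain a gauge transformation $g$ and an integer $r'\ge1$ such that
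$$\kappa_i(g)=0\quad\mbox{for }i<j\,,\qquad\kappa_j(g)=r'\,[I_jz]\,.$$
The classes $[I_jz]$ span $H^j(M;V_j)$, again by Theorem \ref{serre}. A descending induction on $j$ shows that the image of $\kappa$ spans $\cH$.
\end{proof}

\subsection{Optimality of the exponents}\label{appsharp}

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix $\xi\in\g\setminus\{0\}$, chosen central if $\g$ has a nontrivial center. Let $\phi$ be a real $1$-form, compactly supported in $\B_1$, which on $\B_{3/4}$ equals $x_1dx_2$ if $n\le3$ and $x_1dx_2+x_3dx_4$ if $n\ge4$. For $t>0$, put
$$a_t:=t\,\phi\,\xi\qquad\mbox{and}\qquad L(t):=\inf_{g:\B_1\to G}\|a_t^g\|_{L^\infty(\B_1)}\,.$$
The curvature of $a_t$ is $t\,d\phi\,\xi$. Let $\Gamma$ be the circle of radius $1/2$ in the $(x_1,x_2)$-plane. We establish three lower bounds.

First, the holonomy of $a_t^g$ along $\Gamma$ is conjugate to $\exp(-\pi t\xi/4)$, and its distance to $1$ is at most $|\Gamma|\,\|a_t^g\|_{L^\infty}$. Hence, for some $t_0,c>0$,
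\begin{equation}\label{low1}
L(t)\ge ct\quad\mbox{for }0<t\le t_0\,.
\end{equation}

Second, if $\xi$ is central, it is orthogonal to $[\g,\g]$, so that the form $\langle g^{-1}dg,\xi\rangle$ is closed. Then $\int_\Gamma\langle a_t^g,\xi\rangle=\pi t|\xi|^2/4$, and therefore
\begin{equation}\label{low2}
L(t)\ge ct\quad\mbox{for all }t>0\,,\quad\mbox{if }p_*=n\,.
\end{equation}

Third, let $n\ge4$ and let $D$ be the ball of radius $1/2$ in $\R^4\times\{0\}$. For $a=a_t^g$, Stokes' formula gives
$$2t^2\,|D|\,\tr(\xi^2)=\int_D\tr(F_a\wedge F_a)=\int_{\partial D}\tr\Big(a\wedge F_a-\frac13\,a\wedge a\wedge a\Big)\,.$$
Since $\tr(\xi^2)=-|\xi|^2\ne0$, we get $t^2\lesssim tL(t)+L(t)^3$. Thus
\begin{equation}\label{low3}
L(t)\ge c\,t^{2/3}\quad\mbox{for }t\ge1\,,\quad\mbox{if }n\ge4\,.
\end{equation}

Estimate \eqref{est1} implies $L(t)\lesssim t^{\theta(p)}$ for all $t>0$. By \eqref{low1}, this forces $\theta(p)\le1$, that is $p\ge n$. If $p_*<\infty$, then \eqref{low2} or \eqref{low3} forces $\theta(p)\ge\theta(p_*)$, that is $p\le p_*$. This proves the first assertion.

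Let now $M$ be closed. Changing $A_0$ alters $\|A^g-A_0\|_{L^\infty}$ by a bounded amount. We may therefore assume that $A_0=0$ in a trivialization over a coordinate ball $\B_1$. For $\mu\ge1$, let $A_{t,\mu}$ be the sum of $A_0$ and of the pull-back of $a_t$ by $x\mapsto\mu x$. Then
$$\|F_{A_{t,\mu}}\|_{L^p}\lesssim1+t\mu^{2-n/p}\qquad\mbox{and}\qquad\inf_g\|A_{t,\mu}^g-A_0\|_{L^\infty}\gtrsim\mu L(t)\,.$$
Let $p\ge n$. Taking $t=t_0$ and $\mu\to\infty$ shows that the exponent in \eqref{est2} must be at least $\theta(p)$. If $p_*<\infty$, taking $\mu=1$ and $t\to\infty$ shows that it must be at least $\theta(p_*)$. As $\theta$ is decreasing, the exponent $\theta(\min(p,p_*))$ is optimal.

Finally, let $n/2<p<n$ and take $t=t_0\mu^{n/p-2}$. The curvatures stay bounded in $L^p$, whereas \eqref{low1} gives $\mu L(t)\gtrsim\mu^{n/p-1}\to\infty$ as $\mu\to\infty$. By H\"older's inequality, the same family covers all smaller values of $p$.
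\end{proof}

\end{document}
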